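\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bx}{\mathbf x}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\jw}{\langle w\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Dissipative particle dynamics and Navier--Stokes]{Alignment with thermal noise.\\ From dissipative particle dynamics to the compressible Navier--Stokes equations}
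\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compressible Navier--Stokes equations are the hydrodynamic limit of dissipative particle dynamics at a fixed positive temperature. The $N$ particles move on a torus of dimension $d\le3$. Within a range $\e$ they align their velocities, repel or attract each other, and exchange random impulses. If $\e\to0$ and $N\e^{2d}\to\infty$, their density and momentum converge, with an explicit rate, to the Navier--Stokes solution for as long as it is smooth and free of vacuum. The initial velocities need not be Maxwellian, the pressure need not be monotone, and the viscosity may be constant or depend on the density. The proof uses a bound on entropy dissipation resembling an enhancement estimate that Shvydkoy and Tadmor used for the singular Euler alignment system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
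\tableofcontents

\section{Introduction and statement of main results.}

This paper concerns the microscopic origin of the barotropic Navier--Stokes system on $\T^d=\R^d/\Z^d$, $d\le3$,
\begin{equation}\label{e:NS}
\left\{
\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\n P(\rho)=\dv\big(\rho^2\gamma(\rho)^2\,\bS(u)\big),
\end{aligned}\right.
\end{equation}
where $\bS(u)=\eta_1(\n u+\n u^\top+\dv u\,I)+\eta_2\n u$ and $(\n u)_{ab}=\p_bu_a$. On the microscopic side we take $N$ particles which align their velocities and are kept at unit temperature by a random exchange of momentum,
\begin{equation}\label{e:DPD}
\left\{
\begin{aligned}
\mathrm dx_i&=v_i\dd t,\\
\mathrm dv_i&=\frac1N\sum_{j}\big(\Phi_{ij}(v_j-v_i)+F_{ij}\big)\dd t+\sqrt{\frac2N}\sum_{j\ne i}\sigma_{ij}\dd B_{ij}.
\end{aligned}\right.
\end{equation}
To define the coefficients, fix smooth radial functions $\theta,\omega_1,\omega_2$ supported in the unit ball. We assume that $\theta\ge0$, $\theta(0)>0$, $\int\theta=1$, and that $\omega_1,\omega_2$ are not both identically zero. Let $\sigma(z)$ be the $d\times(d+1)$ matrix $[\,\omega_1(z)z\ \ \omega_2(z)I\,]$, and put
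\[
\Phi=\sigma\sigma^\top=\omega_1^2\,z\otimes z+\omega_2^2I,\qquad
\theta_\e=\e^{-d}\theta(\cdot/\e),\qquad \sigma_\e=\e^{-\frac{d+2}2}\sigma(\cdot/\e),\qquad \Phi_\e=\sigma_\e\sigma_\e^\top .
\]
Fix also smooth functions $\gamma>0$ and $\psi$ on $(0,\infty)$, bounded in absolute value by some power of $s+1/s$. With $x_{ij}=x_i-x_j$, the local densities, friction matrices and conservative forces are
\[
\rho_i=\frac1N\sum_j\theta_\e(x_{ij}),\qquad \Phi_{ij}=\gamma(\rho_i)\gamma(\rho_j)\Phi_\e(x_{ij}),\qquad F_{ij}=-\big(\psi(\rho_i)+\psi(\rho_j)\big)\n\theta_\e(x_{ij}).
\]
For $i<j$ we set $\sigma_{ij}=-\sigma_{ji}=\sqrt{\gamma(\rho_i)\gamma(\rho_j)}\,\sigma_\e(x_{ij})$, and $B_{ij}=B_{ji}$ are independent standard Brownian motions in $\R^{d+1}$. Thus the total momentum is conserved. The coefficients of \eqref{e:NS} are
\begin{equation}\label{e:coef}
P(\rho)=\rho+\rho^2\psi(\rho),\qquad \eta_1=\frac{1}{2d(d+2)}\int\omega_1^2|z|^4\dd z,\qquad \eta_2=\frac1{2d}\int\omega_2^2|z|^2\dd z .
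\end{equation}

For $\omega_2=0$ and constant $\gamma,\psi$, the system \eqref{e:DPD} is the \emph{dissipative particle dynamics} of Hoogerbrugge and Koelman \cite{HK}, in the form given to it by Espa\~nol and Warren \cite{EW}. A non-constant $\psi$ gives its many-body version \cite{PF}. The choice $\gamma(\rho)=1/\rho$ is that of smoothed dissipative particle dynamics \cite{ER}. It turns \eqref{e:NS} into the classical system with constant viscosities, whose right hand side is $(\eta_1+\eta_2)\Delta u+2\eta_1\n\dv u$. Finally, $\omega_1=\psi=0$, $\gamma=1$ is the Cucker--Smale model \cite{CS} with a momentum conserving thermostat.

These particle systems are widely used to simulate viscous fluids. That their large scale behavior obeys the Navier--Stokes equations was derived formally by Espa\~nol \cite{Es} and by Marsh, Backx and Ernst \cite{MBE}. To our knowledge no proof has been given. The closest rigorous results are for \emph{cold} particles. Oelschl\"ager \cite{Oe} derived the Euler equations from moderately interacting Hamiltonian particles. Correa and Olivera \cite{CO} added friction and an environmental noise, and obtained a stochastic barotropic Navier--Stokes system. In both works the data are monokinetic and the pressure is produced by the potential. The passages from Cucker--Smale particles to the pressureless Euler alignment system in \cite{CC,FP} are monokinetic as well. At positive temperature, Karper, Mellet and Trivisa \cite{KMT} obtained the isothermal Euler alignment system starting from a kinetic equation. Starting from particles, one knows how to reach the compressible Euler equations \cite{OVY,DHM} and the incompressible Navier--Stokes equations \cite{EMY,QY,DHM}. In none of these positive temperature limits does a compressible flow retain its viscosity.

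In this paper we prove the limit from \eqref{e:DPD} to \eqref{e:NS}. We work with Yau's relative entropy \cite{Yau}, combined with exponential moment bounds in the manner of Jabin and Wang \cite{JW}. The obstacle is the viscous force. A density fluctuation of size one at scale $\e$ produces a force of size $1/\e$, which the entropy cannot control. We absorb it into the dissipation. A similar step appears in the scheme of Shvydkoy and Tadmor \cite{ST} for the Euler alignment system with kernel $|x|^{-1-\alpha}$. There, two-sided bounds on the density make the alignment commutator uniformly elliptic. The terms in which a derivative falls on the density are then absorbed by the \emph{enhancement of dissipation}
\begin{equation}\label{e:ST}
\mathrm D_\alpha u'\ge B|u'|^2-C(B)V^2,\qquad B>0,
\end{equation}
where $\mathrm D_\alpha$ is the pointwise dissipation and $V$ is the amplitude of $u$; see \cite[Lemma 3.2]{ST}, which refines the nonlinear maximum principle of Constantin and Vicol \cite{CV}. We prove an $L^2$ counterpart of \eqref{e:ST} for clouds of particles, with $B\sim\e^{-2}$ and a coarse grained velocity in the role of $V$. We apply it to the entropy dissipation.

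The density bounds, which in \cite{ST} come from a conservation law, have to be obtained differently. A single void of size $\e$ costs an entropy of order $N\e^d$ only. We therefore kill the process when a void or a cluster appears, and charge the lost probability to the entropy. This requires a reference state whose entropy error is $o(N\e^d)$. A local Maxwellian is too crude for that when $d\ge2$, and we add to it a Chapman--Enskog term. Corrected reference states were used for the incompressible limit in \cite{EMY}.

Let $M$ be the standard Gaussian density on $\R^d$. The particles are initially independent, with common law
\begin{equation}\label{e:data}
g_0(x,v)=\rho_0(x)\,M(w)\,m_0(x,w),\qquad w=v-u_0(x).
\end{equation}
Here $m_0$ is any smooth function which is bounded together with all its derivatives, has a positive lower bound, and satisfies $\int (1,w)\,Mm_0\dd w=(1,0)$ for every $x$. In particular the data need not be close to local equilibrium.

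\begin{theorem}[Navier--Stokes limit of dissipative particle dynamics]\label{t:main}
Let $d\le3$, and let $(\rho,u)\in C^\infty([0,T]\times\T^d)$ solve \eqref{e:NS},\eqref{e:coef}, with $\rho>0$, $\int\rho=1$ and initial value $(\rho_0,u_0)$. Let $(x_i,v_i)$ solve \eqref{e:DPD} with the data \eqref{e:data}. Suppose that $\e=\e_N\to0$ and $N\e^{2d}\to\infty$, and put
\[
\cE=\e^4+\frac1{N\e^d},\qquad\text{so that}\quad \e^{-d}\cE\to0 .
\]
There are $C,c>0$ such that the following holds for all large $N$ and all $t\in[0,T]$. For every measurable $\varphi$ with $|\varphi|\le1$ and every $\tau>0$,
\begin{equation}\label{e:LLN}
\mathbb P\Big(\Big|\frac1N\sum_i\varphi(x_i(t))\,\big(1,v_i(t)\big)-\int\varphi\,(\rho,\rho u)(x,t)\dd x\Big|>\tau\Big)\le C(\tau^{-2}+\e^{-d})\,\cE .
\end{equation}
Moreover, the joint law $f^{N,k}(t)$ of any $k$ particles approaches the product of the local Maxwellians $\cM=\rho(x,t)M(v-u(x,t))$:
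\begin{equation}\label{e:chaos}
\big\|f^{N,k}(t)-\cM^{\otimes k}\big\|_{L^1}\le Ck\big(\cE^{1/2}+e^{-ct/\e^2}\big)+C\e^{-d}\cE .
\end{equation}
\end{theorem}

No sign condition is imposed on $\psi$ or $P'$. The term $\rho$ in the pressure is thermal, and is absent for cold particles. The restriction $d\le3$ comes from the requirement $\e^4\ll\e^d$. We do not know whether $N\e^{2d}\to\infty$ can be relaxed to $N\e^d\to\infty$. The theorem does not cover a bounded number of neighbors per particle, or weights which are not smooth. It is a consequence of the entropy bound in Lemma~\ref{l:kill} below.

\section{Preliminary a priori bounds}

Constants may depend on $T$, the solution $(\rho,u)$, $m_0$ and the fixed functions in \eqref{e:DPD}, but not on $N,\e,t$. We take $N$ so large that $\e$ is small and $N_\e:=N\e^d\ge\e^{-d}$. We write $z=(x,v)$, $w=v-u(x,t)$, $\jw^2=1+|w|^2$ and $\bx=(x_1,\dots,x_N)$. A function of $z$ with a subscript $i$ is evaluated at $z_i$, with the exception of $\rho_i$, defined above. Finally,
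\[
\mu=\frac1N\sum_i\delta_{x_i},\qquad \nu=\mu-\rho\dd x .
\]

$\bullet$ (\emph{Consistency of the forces}). Let $\bar\rho=\theta_\e*\rho$, $\bar\gamma=\gamma(\bar\rho)$, $\bar\psi=\psi(\bar\rho)$, and
\[
\begin{aligned}
\bar\Phi(x,y)&=\bar\gamma(x)\bar\gamma(y)\Phi_\e(x-y),\\
K(x,y)&=\bar\Phi(x,y)(u(y)-u(x))-(\bar\psi(x)+\bar\psi(y))\n\theta_\e(x-y).
\end{aligned}
\]
The kernel $K$ is antisymmetric, vanishes for $|x-y|>\e$, and satisfies $|\n_y^jK|\lesssim\e^{-d-1-j}$. Set
\[
A_\e(x)=\int K(x,y)\rho(y)\dd y,\qquad \Gamma_\e(x)=\int\bar\Phi(x,y)\rho(y)\dd y .
\]
Since $\Phi$ is even and isotropic, Taylor's formula gives for smooth $b>0$
\[
\int\Phi_\e(x-y)(u(y)-u(x))b(y)\dd y=b^{-1}\dv\big(b^2\,\bS(u)\big)+O(\e^2).
\]
We take $b=\bar\gamma\rho$ and note that $\bar\rho=\rho+O(\e^2)$. The conservative part of $A_\e$ equals $-\bar\psi\n\bar\rho-\n\theta_\e*(\bar\psi\rho)=-\rho^{-1}\n(\rho^2\psi(\rho))+O(\e^2)$. Hence, by \eqref{e:NS}, in every $C^j$ norm
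\begin{equation}\label{e:cons}
A_\e=A+O(\e^2),\quad A:=u_t+u\cdot\n u+\n\log\rho,\qquad \Gamma_\e=\e^{-2}\lambda I+O(1),
\end{equation}
where $\lambda=\rho\gamma(\rho)^2\,\frac1d\operatorname{tr}\int\Phi$ is smooth and positive.

\smallskip
$\bullet$ (\emph{The reference state}). Let $\cO=\Delta_w-w\cdot\n_w$ be the Ornstein--Uhlenbeck operator. Let $0\le\vartheta\le1$ be a smooth radial cut-off, equal to $1$ on the unit ball and supported in the ball of radius $2$. Define
\[
m^L(t,x,\cdot)=e^{s\cO}m_0(x,\cdot),\qquad s=\e^{-2}\int_0^t\lambda(x,t')\dd t',
\]
\[
\chi(t,x,w)=-\frac{\e^2}{2\lambda}\,\n u:\big(\vartheta(\sqrt\e\,w)\,w\otimes w-c_\e I\big),
\]
where $c_\e\in(0,1)$ is chosen so that $\int\chi M\dd w=0$. The first function describes the initial layer, and the second is the Chapman--Enskog term. Our reference state is
\[
g=\rho\,M(w)\,m(t,x,w),\qquad m=m^L+\chi,\qquad G=g^{\otimes N}.
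\]
Put $a(t)=1+\e^{-2}e^{-ct/\e^2}$ with $c=\frac12\min\lambda$. Then $\e^2a\le2$ and $\int_0^Ta\dd t\lesssim1$. We shall need the functions
\[
\beta=\n_w\log m,\qquad p=w-\beta=-\n_v\log g,\qquad q=\n_w\beta-p\otimes\beta,
\]
and the defect of $g$ in the mean field equation,
\[
r=\frac1g\Big(-(\p_t+v\cdot\n_x)g+\dv_v\big(g\,(\Gamma_\e\beta-A_\e)\big)\Big).
\]

\begin{lemma}\label{l:ref}
We have $1\lesssim m\lesssim1$, $|m-1|\lesssim\e^2a\jw^2$ and $\int(1,v)g\dd v=(\rho,\rho u)$. For each $x$, the functions $\beta,p,q$ have zero mean with respect to $g\dd v$, and
\[
|\beta|\lesssim\min\{1,\e^2a\jw\},\qquad |p|\lesssim\jw,\qquad |q|\lesssim\e^2a\jw^2 .
\]
The defect satisfies
\begin{equation}\label{e:r}
\int rg\dd z=0,\qquad |r|\lesssim\min\{\jw^2,\ \e^2a\jw^6\}.
\end{equation}
\end{lemma}

\begin{proof}
Mehler's formula reads $m^L=\int m_0(x,e^{-s}w+\sqrt{1-e^{-2s}}\,y)M(y)\dd y$. It shows that $m^L$ has the same upper and lower bounds as $m_0$, and that $|\n_wm^L|+|\n_w^2m^L|\lesssim e^{-s}$. The moments $\int(1,w)Mm^L\dd w=(1,0)$ are preserved, so $|m^L-1|\lesssim e^{-s}\jw$. The same bound holds for $e^{s\cO}\n_xm_0$, since $\n_xm_0$ has zero $M$-mean. As $|\n_xs|\lesssim s$,
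\[
|\n_xm^L|=|e^{s\cO}\n_xm_0+\n_xs\,\cO m^L|\lesssim(1+s)e^{-s}\jw\lesssim\e^2a\jw .
\]
The function $\chi$ is even in $w$, and
\[
|\chi|+|\p_t\chi|+|\n_x\chi|\lesssim\min\{\e,\e^2\jw^2\},\qquad|\n_w\chi|\lesssim\min\{\e,\e^2\jw\},\qquad|\n_w^2\chi|\lesssim\e^2.
\]
This gives the bounds on $m,\beta,p,q$ and the moments of $g$. The means vanish because $gp=-\n_vg$, $gq=\n_v(g\beta)$ and $\int wg\dd v=0$. Also $\int rg=-\frac{\mathrm d}{\mathrm dt}\int g=0$.

By the continuity equation and the definition of $A$,
\[
(\p_t+v\cdot\n_x)\log\big(\rho M(w)\big)=w\cdot A+\n u:(w\otimes w-I).
\]
Using $\p_tm^L=\e^{-2}\lambda\cO m^L$, and taking the derivatives of $m$ and $\chi$ at fixed $w$, we find
\[
\begin{aligned}
mr={}&\big[\e^{-2}\lambda\cO\chi-\n u:(w\otimes w-I)\big]+m\,w\cdot(A_\e-A)+(1-m)\n u:(w\otimes w-I)\\
&-\p_t\chi-v\cdot\n_xm+(u_t+v\cdot\n u-A_\e)\cdot\n_wm+(\n_w-w)\cdot(\Gamma_\e-\e^{-2}\lambda I)\n_wm .
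\end{aligned}
\]
Since $\cO(w\otimes w)=-2(w\otimes w-I)$, the bracket vanishes for $|w|\le\e^{-1/2}$. Elsewhere it is $O(|w|^2)$, and there $|w|^2\le\e^2|w|^6$. Each of the other terms obeys the bound in \eqref{e:r}, by \eqref{e:cons} and the estimates above.
\end{proof}

$\bullet$ (\emph{Entropy balance}). The law $f^N$ of \eqref{e:DPD} solves $\p_tf^N=\cL^*f^N$, where
\[
\cL^*f=-\sum_iv_i\cdot\n_{x_i}f+\frac1N\sum_{i,j}\dv_{v_i}\Big(\Phi_{ij}\big(\n_{ij}f+(v_i-v_j)f\big)-F_{ij}f\Big),\qquad\n_{ij}=\n_{v_i}-\n_{v_j}.
\]
Let $\varkappa(\bx)\ge0$ be a smooth symmetric killing rate, to be chosen in Section~\ref{s:step2}, and let $f$ solve
\[
\p_tf=\cL^*f-\varkappa f,\qquad f(0)=g_0^{\otimes N}.
\]
For fixed $N$ the coefficients are smooth and at most linear in the velocities. The Feynman--Kac formula shows that $f$ is smooth, that $0<f\le f^N$, and that $f$ and its derivatives decay in the velocities faster than any exponential. This justifies the integrations by parts below (add a small multiple of $G$ to $f$ inside the logarithm, and let it tend to zero). Define
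\[
\cH=\int\Big(f\log\frac fG-f+G\Big),\qquad \cI=\frac1{2N}\sum_{i,j}\int f\;\n_{ij}\log\frac fG\cdot\Phi_{ij}\n_{ij}\log\frac fG .
\]
The integrand of $\cH$ is non-negative. The diffusion chain rule gives the usual identity
\begin{equation}\label{e:bal}
\frac{\mathrm d}{\mathrm dt}\cH+\cI=\int f\,\cR-\int\varkappa f\log\frac fG,\qquad \cR=\frac{\cL^*G-\p_tG}{G}.
\end{equation}
To compute $\cR$, introduce the fluctuations of the force and of the friction,
\[
R_i=\frac1N\sum_j\big(\Phi_{ij}(u_j-u_i)+F_{ij}\big)-A_\e(x_i),\qquad \Xi_i=\frac1N\sum_{j\ne i}\Phi_{ij}-\Gamma_\e(x_i).
\]
They depend on $\bx$ and $t$ only. We have $\n_{ij}G+(v_i-v_j)G=(u_i-u_j+\beta_i-\beta_j)G$, and
\[
\frac1N\sum_j\big(\Phi_{ij}(u_i-u_j+\beta_i-\beta_j)-F_{ij}\big)=(\Gamma_\e\beta-A_\e)_i-R_i+\Xi_i\beta_i-\frac1N\sum_{j\ne i}\Phi_{ij}\beta_j .
\]
Applying $G^{-1}\dv_{v_i}(G\,\cdot)=\dv_{v_i}-\,p_i\,\cdot$ and summing over $i$, we obtain
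\begin{equation}\label{e:R}
\cR=\sum_ir_i+\sum_i\Xi_i:q_i+\frac1N\sum_{i\ne j}p_i\cdot\Phi_{ij}\beta_j+\sum_ip_i\cdot R_i=:\cR_1+\cR_2+\cR_3+\cR_4 .
\end{equation}

$\bullet$ (\emph{Exponential moments}). Young's inequality gives, for every real $y$,
\begin{equation}\label{e:young}
fy\le f\log\frac fG-f+Ge^y .
\end{equation}
Given a set $E$ and an observable $Y$, take $y=Y-\log^+\int_EGe^Y$ and use $\int f\le1$. Then
\begin{equation}\label{e:ent}
\int_EfY\le\cH+1+\log^+\int_EGe^Y .
\end{equation}
Under $G$, conditionally on $\bx$, the velocities are independent and their densities are at most $CM(w_i)$. Write $\E_\bx$ for this conditional expectation. If $y=y(z_i)$ has zero conditional mean, then by the standard bounds for sub-Gaussian and sub-exponential variables
\begin{equation}\label{e:subg}
\E_\bx e^{b\cdot y}\le e^{C|b|^2}\qquad
\begin{cases}\text{for all }b,&\text{if }|y|\le\langle w_i\rangle,\\ \text{for }|b|\le c,&\text{if }|y|\le\langle w_i\rangle^2.\end{cases}
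\end{equation}

$\bullet$ (\emph{Two-sided bounds on the particle density}). Partition $\T^d$ into cubes $Q$ of side $h\in[\kappa\e/2,\kappa\e]$. The small constant $\kappa$ will be fixed in Lemma~\ref{l:enh}. With $\rho_-$ and $\rho_+$ the minimum and maximum of $\rho$ on $[0,T]\times\T^d$, the set of \emph{good configurations} is
\[
\cG=\big\{\bx:\ \tfrac12\rho_-h^d\le\mu(Q)\le2\rho_+h^d\ \text{ for all }Q\big\}.
\]
For all small $\kappa$, Riemann sums for $\theta_\e$ show that
\begin{equation}\label{e:rhoi}
\tfrac14\rho_-\le\rho_i\le4\rho_+\qquad\text{on }\cG .
\end{equation}
Under $G$ the positions are independent with law $\rho$. By Chernoff's bound,
\begin{equation}\label{e:cher}
G(\cG^c)\le2h^{-d}e^{-cN_\e}.
\end{equation}

$\bullet$ (\emph{Density fluctuations}). Let $\pi_n$, $n\in\Z^d$, be probability weights proportional to $(1+|n|)^{-4}$, and define
\[
\delta_Q^2=\sum_n\pi_n\Big|h^{-d}\int_Qe^{\mathrm i\pi n\cdot x/h}\dd\nu\Big|^2,\qquad \cF=\sum_Qh^d\delta_Q^2 .
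\]
Suppose that $\e^j|\n^j\varphi|\le1$ for $0\le j\le4$ on the doubled cube $2Q$. Multiplying $\varphi$ by a cut-off equal to $1$ on $Q$ and expanding in a Fourier series on $2Q$, we obtain
\begin{equation}\label{e:test}
\Big|\int_Q\varphi\dd\nu\Big|\lesssim h^d\delta_Q .
\end{equation}
Let $Q^*$ be the $3\e$-neighborhood of $Q$, and $\delta_Q^*$ the sum of $\delta_{Q'}$ over the cubes $Q'$ that meet $Q^*$. On $\cG$ we have $\delta^*_Q\lesssim1$ and $\sum_Qh^d(\delta_Q^*)^2\lesssim\cF$. Let $\bx\in\cG$, $x_i\in Q$ and $|x_{ij}|\le\e$. By \eqref{e:test}, $|\rho_j-\bar\rho(x_j)|=|\theta_\e*\nu(x_j)|\lesssim\delta_Q^*$, and the same holds for $\rho_i$. Together with \eqref{e:rhoi} this yields $|\Phi_{ij}-\bar\Phi(x_i,x_j)|\lesssim\e^{-d-2}\delta_Q^*$, and a similar bound for $F_{ij}$. Therefore, for $x_i\in Q$,
\begin{equation}\label{e:split}
R_i=\int K(x_i,y)\dd\nu(y)+\frac1N\sum_jE_{ij},\qquad E_{ij}=-E_{ji},\quad|E_{ij}|\lesssim\e^{-d-1}\delta_Q^*\,\mathbf 1_{|x_{ij}|\le\e},
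\end{equation}
and, using \eqref{e:test} once more,
\begin{equation}\label{e:Xi}
\Big|\int K(x_i,y)\dd\nu(y)\Big|\lesssim\e^{-1}\delta_Q^*,\qquad\e^2|\Xi_i|\lesssim\delta_Q^*+N_\e^{-1}.
\end{equation}
The term $N_\e^{-1}$ accounts for the omitted index $j=i$.

\begin{lemma}\label{l:LD}
There is $c>0$ such that $\int_\cG G\,e^{cN\cF}\le e^{C\e^{-d}}$.
\end{lemma}

\begin{proof}
By convexity of the exponential, it suffices to bound $\int_\cG G\exp\big(\frac12\sum_QY_Q^2\big)$ for one small $c$, where
\[
Y_Q=\sqrt{cNh^{-d}}\int_Q\phi\dd\nu
\]
and $\phi$ is an arbitrary real function with $|\phi|\le1$. On $\cG$ we have $|Y_Q|\le\ell:=3\rho_+\sqrt{cNh^d}$. If $y$ is a standard Gaussian variable and $|Y|\le\ell$, then
\[
\E\big[e^{yY}\mathbf 1_{|y|\le\ell+1}\big]\ge e^{Y^2/2}\,\mathbb P(|y|\le1)\ge\tfrac12e^{Y^2/2}.
\]
Use this with an independent $y_Q$ for each cube. We have $\sum_Qy_QY_Q=N\int\varphi\dd\nu$, where $\varphi=\sqrt{c/(Nh^d)}\,y_Q\phi$ on $Q$. Since $Nh^d\ge1$, the bounds $|y_Q|\le\ell+1$ imply $|\varphi|\le1$ when $c$ is small. By independence of the positions,
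\[
\int G\,e^{N\int\varphi\dd\nu}\le\exp\Big(CN\int\varphi^2\rho\dd x\Big)\le\exp\Big(Cc\rho_+\sum_Qy_Q^2\Big).
\]
If $Cc\rho_+\le\frac14$, each Gaussian integral is at most $\sqrt2$. The total is at most $(2\sqrt2)^{h^{-d}}$.
\end{proof}

\section{Proof of the main result}

\subsection{Enhanced dissipation and the commutator}
In this subsection $\bx\in\cG$ is fixed and nothing is random. For $\zeta=(\zeta_1,\dots,\zeta_N)\in(\R^d)^N$ put
\[
\|\zeta\|^2=\frac1N\sum_i|\zeta_i|^2,\qquad D(\zeta)=\frac1{N^2}\sum_{i,j}(\zeta_i-\zeta_j)\cdot\Phi_{ij}(\zeta_i-\zeta_j).
\]
For a smooth field $W$ let $[W]_Q=\sum_{j=1}^4\e^{j-1}\sup_{Q^*}|\n^jW|$.

\begin{lemma}[Enhancement of dissipation for a particle cloud]\label{l:enh}
If $\kappa$ is small enough, then for every $\zeta$ there is a smooth field $W$ on $\T^d$ such that $\sum_Qh^d\sup_{Q^*}|W|^2\lesssim\|\zeta\|^2$ and
\begin{equation}\label{e:enh}
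\frac{\e^{-2}}N\sum_i|\zeta_i-W(x_i)|^2+\frac{\e^{-d-2}}{N^2}\sum_{|x_{ij}|\le\e}|\zeta_i-\zeta_j|^2+\sum_Qh^d[W]_Q^2\lesssim D(\zeta).
\end{equation}
\end{lemma}

The first term gives $D(\zeta)\ge c\e^{-2}\|\zeta\|^2-C\e^{-2}\int|W|^2\dd\mu$, which resembles \eqref{e:ST}. When $\omega_2=0$ the friction does not see rigid rotations, and the other two terms amount to a discrete version of the nonlocal Korn inequality, cf.\ \cite{Me}.

\begin{proof}
Divide each cube $Q$ into cells $U_i$ of equal volume, one for each particle $x_i\in Q$, and set $Z=\zeta_i$ on $U_i$. Since $\bx\in\cG$,
\[
(2\rho_+N)^{-1}\le|U_i|\le2(\rho_-N)^{-1}.
\]
Consider the three quadratic forms
\[
\begin{gathered}
J_\Phi=\iint\big|\sigma_\e(x-y)^\top(Z(x)-Z(y))\big|^2\dd x\dd y,\qquad
J_0=\e^{-d-2}\iint_{|x-y|\le2\e}|Z(x)-Z(y)|^2\dd x\dd y,\\
J=\sum_{\xi\in2\pi\Z^d}\min\{|\xi|^2,\e^{-2}\}\,|\hat Z(\xi)|^2 .
\end{gathered}
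\]
By Plancherel's theorem $J_0\lesssim J$. The symbol of $J_\Phi$ is $2\e^{-2}\int\Phi(z)(1-\cos(\e\xi\cdot z))\dd z$. For unit vectors $e$ and all $y\in\R^d$ we claim that
\[
\int e\cdot\Phi(z)e\;(1-\cos(y\cdot z))\dd z\gtrsim\min\{|y|^2,1\}.
\]
Indeed, $e\cdot\Phi e$ is non-negative, and positive on an open set, so the integral is positive for $y\ne0$. For small $y$ it equals $\frac12\int e\cdot\Phi e\,(y\cdot z)^2\dd z+O(|y|^4)$. As $|y|\to\infty$ only the diagonal term $\int e\cdot\Phi e\dd z>0$ survives. The claim follows by compactness, and hence $J\lesssim J_\Phi$.

For $x\in U_i$ and $y\in U_j$ we have $|\sigma_\e(x-y)-\sigma_\e(x_{ij})|\lesssim\kappa\,\e^{-\frac{d+2}2}\mathbf 1_{|x-y|\le2\e}$. By \eqref{e:rhoi}, the weights $\gamma(\rho_i)$ are bounded below. Thus
\[
J\le CJ_\Phi\le C'D(\zeta)+C'\kappa^2J_0\le C'D(\zeta)+C''\kappa^2J,
\]
with constants independent of $\kappa$. We now fix $\kappa$ so small that the last term is absorbed. Then $J_0\lesssim J\lesssim D(\zeta)$, which bounds the second term in \eqref{e:enh}.

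Let $W=\theta_\e*\theta_\e*Z$. Estimating the outer convolution by Cauchy--Schwarz, we get
\[
\sum_Qh^d\sup_{Q^*}|W|^2\lesssim\|Z\|_{L^2}^2\lesssim\|\zeta\|^2,\qquad\sum_Qh^d[W]_Q^2\lesssim\|\n\theta_\e*Z\|_{L^2}^2\lesssim J .
\]
Finally, $\|Z-W\|_{L^2}^2\lesssim\e^2J$ by Plancherel's theorem, and $|W(x)-W(x_i)|\lesssim\e[W]_Q$ for $x\in U_i\subset Q$. These two facts bound the first term in \eqref{e:enh}.
\end{proof}

We can now absorb the force fluctuation. By \eqref{e:Xi} it is of size $\delta_Q^*/\e$, but the commutator structure lets us move the factor $1/\e$ from the density to the velocity.

\begin{lemma}\label{l:comm}
For $\bx\in\cG$ and every $\zeta$,
\[
\Big|\frac1N\sum_i\zeta_i\cdot R_i\Big|\lesssim\big(D(\zeta)+\|\zeta\|^2\big)^{1/2}\cF^{1/2}.
\]
\end{lemma}

\begin{proof}
Take $W$ from Lemma~\ref{l:enh}. Since $K$ is antisymmetric and $\int K(x,y)\rho(x)\dd x=-A_\e(y)$,
\[
\iint W(x)\cdot K\dd\mu(x)\dd\nu(y)=\frac12\iint(W(x)-W(y))\cdot K\dd(\mu+\rho)(x)\dd\nu(y)-\int W\cdot A_\e\dd\nu .
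\]
To see this, write $\mu=\nu+\rho$, symmetrize the part with $\nu\otimes\nu$, and add and subtract $W(y)$ in the part with $\rho\otimes\nu$. Denote the two terms on the right by $T_1$ and $T_2$. By \eqref{e:split}, the sum in the lemma is $T_1+T_2+T_3+T_4$, where
\[
T_3=\frac1N\sum_i(\zeta_i-W(x_i))\cdot\int K(x_i,y)\dd\nu(y),\qquad T_4=\frac1{2N^2}\sum_{i,j}(\zeta_i-\zeta_j)\cdot E_{ij}.
\]

For $x\in Q$, the function $y\mapsto(W(x)-W(y))\cdot K(x,y)$ is supported in $|y-x|\le\e$, and its derivatives of order $j\le4$ are $O(\e^{-d-j}[W]_Q)$. By \eqref{e:test} and the bound $(\mu+\rho)(Q)\lesssim h^d$,
\[
|T_1|\lesssim\sum_Qh^d[W]_Q\,\delta_Q^*\lesssim D(\zeta)^{1/2}\cF^{1/2}.
\]
The derivatives of $A_\e$ are bounded by \eqref{e:cons}, so \eqref{e:test} also gives
\[
|T_2|\lesssim\sum_Qh^d\big(\sup_{Q^*}|W|+\e[W]_Q\big)\delta_Q\lesssim\big(D(\zeta)+\|\zeta\|^2\big)^{1/2}\cF^{1/2}.
\]
In $T_3$ we use \eqref{e:Xi} and the first term of \eqref{e:enh}. This gives $|T_3|\lesssim\e D(\zeta)^{1/2}\cdot\e^{-1}\cF^{1/2}$. In $T_4$ we use \eqref{e:split} and the second term of \eqref{e:enh}. Each particle has $O(N_\e)$ neighbors, so $|T_4|\lesssim D(\zeta)^{1/2}\cF^{1/2}$.
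\end{proof}

\subsection{Main theorem --- step 1: entropy production on good configurations}

Note that $N\cE=N\e^4+\e^{-d}\ge1$.

\begin{lemma}\label{l:good}
For any killing rate $\varkappa$ and all $t\in[0,T]$,
\[
\int_\cG f\,\cR\le\frac12\cI+Ca(t)\,(\cH+N\cE).
\]
\end{lemma}

\begin{proof}
We treat the four terms of \eqref{e:R} in turn. For the first three we show that
\begin{equation}\label{e:goal}
\int_\cG G\exp\Big(\frac ca\cR_j\Big)\le e^{CN\cE},\qquad j=1,2,3,
\end{equation}
when $c$ is small. The required bound then follows from \eqref{e:ent}.

For $\cR_1$, apply $e^y\le1+y+y^2e^{|y|}$ to $y=cr/a$. By \eqref{e:r}, $y$ has zero mean, $|y|\le\frac14\jw^2$ and $y^2\lesssim\e^4\jw^{12}$. So $\int ge^y\le1+C\e^4$, and \eqref{e:goal} follows by independence.

For $\cR_2$, recall that $q_i/(\e^2a)$ is conditionally centered and $O(\langle w_i\rangle^2)$, and that $\e^2|\Xi_i|\lesssim1$ on $\cG$. By \eqref{e:subg} and \eqref{e:Xi},
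\[
\E_\bx\exp\Big(\frac ca\cR_2\Big)\le\exp\Big(Cc^2\sum_i\e^4|\Xi_i|^2\Big)\le\exp\big(Cc^2(N\cF+\e^{-d})\big).
\]
It remains to integrate in $\bx$ by Lemma~\ref{l:LD}.

For $\cR_3$ we follow the proof of the Hanson--Wright inequality in \cite{RV}. Write
\[
\frac1a\cR_3=\sum_{i\ne j}p_i\cdot\mathbf M_{ij}\tilde\beta_j,\qquad \mathbf M_{ij}=\frac{\e^2}N\Phi_{ij},\qquad\tilde\beta=\frac\beta{\e^2a}.
\]
The vectors $p_i,\tilde\beta_i$ are conditionally centered and $O(\langle w_i\rangle)$. On $\cG$ the blocks $\mathbf M_{ij}$ are $O(N_\e^{-1})$, and $O(N_\e)$ of them are non-zero in each row and column. So $\mathbf M$ has operator norm $O(1)$, and the square of its Hilbert--Schmidt norm is $O(\e^{-d})$. The sum over $i\ne j$ is four times the average, over all subsets $S$ of indices, of the sums over $i\in S$, $j\notin S$. By Jensen's inequality we may fix $S$. Let $\mathbf M'$ be the corresponding submatrix, and $y$ an independent standard Gaussian vector. The families $(p_i)_{i\in S}$ and $(\tilde\beta_j)_{j\notin S}$ are conditionally independent. Two applications of \eqref{e:subg} give
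\[
\E_\bx e^{4c\,p\cdot\mathbf M'\tilde\beta}\le\E_\bx e^{Cc^2|\mathbf M'\tilde\beta|^2}=\E_\bx\E_ye^{\sqrt{2C}c\,y\cdot\mathbf M'\tilde\beta}\le\E_ye^{C'c^2|\mathbf M'^\top y|^2}\le e^{C''\e^{-d}}.
\]
This completes the proof of \eqref{e:goal}.

The term $\cR_4$ is the one that needs the dissipation. Define
\[
\zeta_i(\bx)=\frac{\int p_if\dd v_1\cdots\mathrm dv_N}{\int f\dd v_1\cdots\mathrm dv_N}.
\]
Since $\n_{v_i}\log(f/G)=\n_{v_i}f/f+p_i$, the vector $\zeta_i$ is also the conditional mean of $\n_{v_i}\log(f/G)$ under $f$. The matrices $\Phi_{ij}$ are non-negative and depend on $\bx$ only. By Jensen's inequality,
\[
N\int fD(\zeta)\le2\,\cI .
\]
As $R_i$ also depends on $\bx$ only, Lemma~\ref{l:comm} gives
\[
\int_\cG f\,\cR_4=\int_\cG f\sum_i\zeta_i\cdot R_i\le\frac12\cI+\frac N4\int f\|\zeta\|^2+CN\int_\cG f\cF .
\]
The last term is $O(\cH+\e^{-d})$, by \eqref{e:ent} and Lemma~\ref{l:LD}. For the middle term take $Y=c\sum_i(\zeta_i\cdot p_i-\frac12|\zeta_i|^2)$. If $c$ is small, then $\E_\bx e^Y\le1$ by \eqref{e:subg}. On the other hand $\int fY=\frac c2N\int f\|\zeta\|^2$. So \eqref{e:ent} gives $N\int f\|\zeta\|^2\lesssim\cH+1$, and the lemma follows.
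\end{proof}

\subsection{Main theorem --- step 2: removal of voids and clusters}\label{s:step2}

Outside $\cG$ we have only crude bounds on $\cR$. We compensate by killing the process there at a high rate. Since $\cG^c$ is very unlikely under $G$, each unit of probability removed takes with it an entropy of order $N_\e$.

\begin{lemma}\label{l:kill}
The rate $\varkappa$ can be chosen so that for all $t\in[0,T]$
\begin{equation}\label{e:final}
\cH(t)\lesssim N\cE,\qquad 1-\int f(t)\lesssim\e^{-d}\cE .
\end{equation}
\end{lemma}

\begin{proof}
For every configuration, $\theta(0)/N_\e\le\rho_i\lesssim\e^{-d}\le N_\e$. By the growth conditions on $\gamma$ and $\psi$, all of $\Phi_{ij}$, $\Xi_i$, $R_i$ are bounded by a fixed power of $N_\e$. So \eqref{e:R} and Lemma~\ref{l:ref} give a constant $L$ such that everywhere
\begin{equation}\label{e:crude}
|\cR|\lesssim N_\e^L\sum_i\langle w_i\rangle^2 .
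\end{equation}
The set $\cG$ is a finite union of products of cubes, so its boundary is a null set. We can therefore choose a smooth symmetric $\varkappa$ with
\[
0\le\varkappa\le N_\e^{L+2},\qquad\varkappa=N_\e^{L+2}\ \text{ on }\cG^c,\qquad G(\varkappa>0)\le G(\cG^c)+e^{-N}\ \text{ on }[0,T].
\]
No derivative of $\varkappa$ enters the estimates.

Let $Y=c_0\e^d\sum_i\langle w_i\rangle^2$, with $c_0$ a small constant. Then $Y\ge c_0N_\e$ and $\E_\bx e^Y\le e^{Cc_0N_\e}$. By \eqref{e:young},
\[
-\int\varkappa f\log\frac fG\le-\int\varkappa fY+\int\varkappa\,Ge^Y .
\]
We fix $c_0$ so that $Cc_0$ is less than half the constant $c$ in \eqref{e:cher}. As $h^{-d}\lesssim N_\e$,
\[
\int\varkappa\,Ge^Y\le N_\e^{L+2}\big(2h^{-d}e^{-cN_\e}+e^{-N}\big)e^{Cc_0N_\e}\lesssim1 .
\]
On $\cG^c$ we have $\frac12\varkappa Y\ge\frac12c_0N_\e^{L+1}\sum_i\langle w_i\rangle^2$, which exceeds $|\cR|$ for large $N$ by \eqref{e:crude}. Thus one half of $\int\varkappa fY$ absorbs $\int_{\cG^c}f\cR$. The other half is at least $\frac12c_0N_\e\int\varkappa f=-\frac12c_0N_\e\frac{\mathrm d}{\mathrm dt}\int f$. Combining this with \eqref{e:bal} and Lemma~\ref{l:good}, we arrive at
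\[
\frac{\mathrm d}{\mathrm dt}\Big(\cH+\frac{c_0}2N_\e\Big(1-\int f\Big)\Big)+\frac12\cI\le Ca(t)\,(\cH+N\cE).
\]
At $t=0$ we have $\int f=1$ and $g=g_0+\rho_0M\chi$, so that
\[
\cH(0)=N\int g_0\log\frac{g_0}g\le N\int\frac{(g_0-g)^2}g\lesssim N\e^4 .
\]
Since $\int_0^Ta\dd t\lesssim1$, Gr\"onwall's lemma gives \eqref{e:final}.
\end{proof}

Theorem~\ref{t:main} now follows. Let $X$ be the vector inside the absolute value in \eqref{e:LLN}. By Lemma~\ref{l:ref}, under $G$ it is an average of $N$ independent centered sub-Gaussian vectors. Hence $\int Ge^{cN|X|^2}\le2$ for small $c$. By \eqref{e:ent} and \eqref{e:final}, $\int f|X|^2\lesssim\cE$. Because $f\le f^N$,
\[
\mathbb P(|X|>\tau)\le\tau^{-2}\int f|X|^2+\Big(1-\int f\Big),
\]
which is \eqref{e:LLN}.

For \eqref{e:chaos}, note that $\int f\ge\frac12$ for large $N$. The symmetric probability density $\tilde f=f/\int f$ satisfies
\[
\|f^N-\tilde f\|_{L^1}\le2\Big(1-\int f\Big)\lesssim\e^{-d}\cE,\qquad\int\tilde f\log\frac{\tilde f}G\le2\cH+\log2\lesssim N\cE .
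\]
Entropy relative to a product measure is superadditive. So the $k$-particle marginal of $\tilde f$ has entropy $O(k\cE)$ relative to $g^{\otimes k}$, and by Pinsker's inequality it lies within $C\sqrt{k\cE}$ of $g^{\otimes k}$ in $L^1$. Finally, by Lemma~\ref{l:ref},
\[
\|g^{\otimes k}-\cM^{\otimes k}\|_{L^1}\le k\|g-\cM\|_{L^1}\lesssim k\e^2a\le k\big(\cE^{1/2}+e^{-ct/\e^2}\big).
\]
This proves \eqref{e:chaos} and completes the proof of the theorem.

\begin{thebibliography}{99}

\bibitem{CC} J.~A. Carrillo and Y.-P. Choi. Mean-field limits: from particle descriptions to macroscopic equations. {\em Arch. Ration. Mech. Anal.}, 241:1529--1573, 2021.

\bibitem{CV} P. Constantin and V. Vicol. Nonlinear maximum principles for dissipative linear nonlocal operators and applications. {\em Geom. Funct. Anal.}, 22:1289--1321, 2012.

\bibitem{CO} J. Correa and C. Olivera. From particle systems to the stochastic compressible Navier--Stokes equations of a barotropic fluid. {\em J. Nonlinear Sci.}, 2025.

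\bibitem{CS} F. Cucker and S. Smale. Emergent behavior in flocks. {\em IEEE Trans. Automat. Control}, 52:852--862, 2007.

\bibitem{DHM} Y. Deng, Z. Hani, and X. Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.

\bibitem{Es} P. Espa\~nol. Hydrodynamics from dissipative particle dynamics. {\em Phys. Rev. E}, 52:1734--1742, 1995.

\bibitem{ER} P. Espa\~nol and M. Revenga. Smoothed dissipative particle dynamics. {\em Phys. Rev. E}, 67:026705, 2003.

\bibitem{EW} P. Espa\~nol and P. Warren. Statistical mechanics of dissipative particle dynamics. {\em Europhys. Lett.}, 30:191--196, 1995.

\bibitem{EMY} R. Esposito, R. Marra, and H.-T. Yau. Navier--Stokes equations for stochastic particle systems on the lattice. {\em Comm. Math. Phys.}, 182:395--456, 1996.

\bibitem{FP} M. Fabisiak and J. Peszek. Inevitable monokineticity of strongly singular alignment. arXiv:2211.01448.

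\bibitem{HK} P.~J. Hoogerbrugge and J.~M.~V.~A. Koelman. Simulating microscopic hydrodynamic phenomena with dissipative particle dynamics. {\em Europhys. Lett.}, 19:155--160, 1992.

\bibitem{JW} P.-E. Jabin and Z. Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. {\em Invent. Math.}, 214:523--591, 2018.

\bibitem{KMT} T. Karper, A. Mellet, and K. Trivisa. Hydrodynamic limit of the kinetic Cucker--Smale flocking model. {\em Math. Models Methods Appl. Sci.}, 25:131--163, 2015.

\bibitem{MBE} C.~A. Marsh, G. Backx, and M.~H. Ernst. Static and dynamic properties of dissipative particle dynamics. {\em Phys. Rev. E}, 56:1676--1691, 1997.

\bibitem{Me} T. Mengesha. Nonlocal Korn-type characterization of Sobolev vector fields. {\em Commun. Contemp. Math.}, 14:1250028, 2012.

\bibitem{Oe} K. Oelschl\"ager. On the connection between Hamiltonian many-particle systems and the hydrodynamical equations. {\em Arch. Ration. Mech. Anal.}, 115:297--310, 1991.

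\bibitem{OVY} S. Olla, S.~R.~S. Varadhan, and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. {\em Comm. Math. Phys.}, 155:523--560, 1993.

\bibitem{PF} I. Pagonabarraga and D. Frenkel. Dissipative particle dynamics for interacting systems. {\em J. Chem. Phys.}, 115:5015--5026, 2001.

\bibitem{QY} J. Quastel and H.-T. Yau. Lattice gases, large deviations, and the incompressible Navier--Stokes equations. {\em Ann. of Math.}, 148:51--108, 1998.

\bibitem{RV} M. Rudelson and R. Vershynin. Hanson--Wright inequality and sub-Gaussian concentration. {\em Electron. Commun. Probab.}, 18, no.~82, 2013.

\bibitem{ST} R. Shvydkoy and E. Tadmor. Eulerian dynamics with a commutator forcing III. Fractional diffusion of order $0<\alpha<1$. {\em Physica D}, 376--377:131--137, 2018.

\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. {\em Lett. Math. Phys.}, 22:63--80, 1991.

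\end{thebibliography}

\end{document}
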